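# Fractal horocycles and exotic unipotent measures in the Apollonian orbifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Horocycle closures are known to be submanifolds in every geometrically finite hyperbolic 3-manifold whose convex core has nonempty interior and compact totally geodesic boundary. We show that this fails when the boundary has cusps. For every $d\in[1,2]$, the Apollonian orbifold and each of its finite covers contain a horocycle whose closure has Hausdorff dimension $d$ and is not a countable union of submanifolds. Their frame bundles also carry a continuum of fully supported, ergodic, horocycle-invariant Radon measures that are singular to the Burger–Roblin measure. Finally, the known classification of horocycle closures fails in every convex cocompact 3-manifold whose bending lamination has a non-closed leaf.

## 1. Introduction

Let $G=\mathrm{PSL}_2(\mathbb C)$ act on $\mathbb H^3=\mathbb C\times(0,\infty)$, and put $o=(0,1)$. For a Kleinian group $\Gamma$ with limit set $\Lambda$, let
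$$X=\Gamma\backslash G,\qquad M=\Gamma\backslash\mathbb H^3,\qquad \pi(\Gamma g)=\Gamma go,\qquad \mathcal E=\{\Gamma g:g(\infty)\in\Lambda\}.$$
Write $n_z(w)=w+z$, and $u_s=n_s$, $v_s=n_{is}$ for real $s$. Put $N=\{n_z\}$ and $U=\{u_s\}$. The *horocycles* of $M$ are the curves $\pi(xU)$.

### Previous results

If $M$ has finite volume, every horocycle closure is a properly immersed submanifold, by Ratner [Ra] and Shah. In infinite volume, the best result in dimension three is due to Kim and Lee [KL], extending the convex cocompact case of McMullen, Mohammadi and Oh [MMO]. Suppose $M$ is geometrically finite and its convex core has nonempty interior and *compact, totally geodesic* boundary. Then:

> **(R)** Every horocycle is closed, or its closure is a compact horosphere, a properly immersed surface parallel to a totally geodesic surface, or all of $M$.

Kim and Lee ask whether a similar classification holds for general geometrically finite acylindrical manifolds.

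One exception to (R) was already known. Zhang [Z2] constructed a convex cocompact acylindrical manifold, bent along closed geodesics, in which a horocycle closure is a union of two geodesic planes. That closure is still a properly immersed surface inside the interior of the core. The example depends on bending, so it does not address totally geodesic boundary with cusps, whose basic instance is the Apollonian orbifold.

For geometrically finite Zariski dense $\Gamma$, the Burger–Roblin measure is, up to scale, the only $N$-invariant ergodic Radon measure with support $\mathcal E$ (Burger, Roblin and Winter; see [W]). It is $U$-ergodic when the critical exponent exceeds $1$, by Mohammadi–Oh [MO] and Maucourant–Schapira [MS]. This includes the Apollonian group. No corresponding classification of $U$-invariant Radon measures is known.

Dal'Bo, Farre, Landesberg and Minsky [DFLM] recently obtained exotic horocyclic minimal sets, exotic measures and closures of fractional dimension. Their examples are specially built surfaces with infinitely generated fundamental group.

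### New results

Say that $\Gamma$ *has a triangle* if its domain of discontinuity contains three disjoint round open discs that are pairwise tangent at parabolic fixed points. After conjugation, the discs are $\{\operatorname{Re}z<0\}$, $\{\operatorname{Re}z>1\}$ and $\{|z-\frac12|<\frac12\}$. Thus
$$\Lambda\subset K:=\{x+iy:\ 0\le x\le1,\ x(1-x)\le y^2\}\cup\{\infty\}.$$

Let $\Sigma\cong S_3$ be the group of Möbius maps permuting $0,1,\infty$. It preserves $K$. Since $\sigma^{-1}\Lambda\subset K$ for $\sigma\in\Sigma$, the parabolics of $\sigma^{-1}\Gamma\sigma$ fixing $\infty$ are vertical translations. Let $\tau_\sigma>0$ be least with $\sigma v_{\tau_\sigma}\sigma^{-1}\in\Gamma$. Call the triangle *commensurable* if the ratios of the $\tau_\sigma$ are rational.

The three discs generate an Apollonian gasket. Its stabilizer in $G$, the Apollonian group, contains $\Sigma$ and $v_1$. So every finite-index subgroup has a commensurable triangle. The torsion-free ones give geometrically finite acylindrical manifolds with totally geodesic core boundary [Z1].

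**Theorem A.** *Let $\Gamma$ have a triangle. Let $d=1$, or, if the triangle is commensurable, let $d\in[1,2]$ be arbitrary. There is a closed $U$-invariant set $Y\subset X$ with the following properties.*

1. *Every $U$-orbit in $Y$ is dense in $Y$. In particular, $\pi(Y)$ is the closure of a horocycle.*
2. *Every nonempty relatively open subset of $Y$ or of $\pi(Y)$ has Hausdorff dimension $d$. Neither set is a countable union of $C^1$ submanifolds.*
3. *Up to scale, $Y$ carries exactly one nonzero $U$-invariant Radon measure.*
4. *If the three discs are components of the domain of discontinuity, then $\pi(Y)$ meets the interior of the convex core.*

**Theorem B.** *Let $\Gamma$ be geometrically finite with a commensurable triangle. There are infinite, conservative, ergodic, $U$-invariant Radon measures $\mu_\theta$ on $X$, for $\frac12<\theta\le1$, with the following properties.*

1. *The support of $\mu_\theta$ is $\mathcal E$.*
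2. *The measure $\mu_\theta$ is singular to every $N$-invariant Radon measure. It gives zero mass to every orbit of every proper closed connected subgroup containing $U$.*
3. *If $\theta\ne\theta'$, then $\mu_\theta$ is singular to every translate of $\mu_{\theta'}$ by the normalizer of $U$.*

**Theorem C.** *Statement (R) fails in every convex cocompact hyperbolic 3-manifold whose bending lamination has a non-closed leaf.*

Thus neither hypothesis on the boundary in [KL] can be dropped. Theorem C applies widely: by Bonahon and Otal [BO], every nonzero measured lamination without closed leaves on the boundary of a convex cocompact acylindrical manifold is the bending lamination of a convex cocompact structure on it.

To my knowledge, Theorems A and B give the first horocycle closures of fractional dimension, and the first exotic fully supported ergodic measures, in acylindrical manifolds. I do not classify all closures or all measures.

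### The idea

In [Z1], Zhang recovers a geodesic plane in the Apollonian orbifold from continued-fraction data on the core boundary, by moving successive tangency points to $\infty$. He shows that elementary planes degenerate by pinching, for example from an ideal quadrilateral to two ideal triangles. He also shows that their complexity is bounded, so pinching cannot be reversed indefinitely among elementary planes.

For a horocycle, it can be reversed indefinitely. A horocycle based at a tangency point crosses the strip $K$ and comes near the limit set in two clusters. We arrange for each cluster to be a slightly bent copy of the previous horocycle. The number of returns to the core then doubles at each step. Each partial quotient of the boundary data prescribes a sideways displacement between two copies, and these displacements determine both the dimension and the measure.

## 2. The construction

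In §§2–6, $\Gamma$ has a triangle, normalized as above.

### Paths

For $b\in\{0,1\}$, let $J_b(z)=b+1/(z-b)$. This is the transposition in $\Sigma$ exchanging $b$ and $\infty$. A *path* is a sequence $\alpha=(\sigma_0,\sigma_1,\dots)$ in $\Sigma$ such that $\sigma_0$ is even and
$$\sigma_k=\sigma_{k-1}J_{b_k},\qquad b_k\in\{0,1\}.$$
So paths are walks on a hexagon.

Let $\mathcal P$ be the compact space of paths. Let $\nu$ be the probability measure giving equal mass to the $3\cdot2^k$ cylinders of length $k$. Put $b_0=0$ and $\omega_k=|b_k-b_{k-1}|$. Under $\nu$, the $\omega_k$ are independent fair bits.

Two paths are *tail equivalent* if they eventually agree. They *split at $k\ge1$* if they agree through $\sigma_{k-1}$ and differ at $\sigma_k$. A *prefix exchange* replaces one initial segment by another with the same length and endpoint.

**Lemma 1.** *Each tail class is dense. The measure $\nu$ is the only probability measure invariant under all prefix exchanges.*

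*Proof.* Any two vertices of equal parity are joined by a walk of length two. This gives density.

Under an invariant measure, conditionally on $\sigma_n$, the sequence $\sigma_n,\dots,\sigma_0$ is a simple random walk. Letting $n\to\infty$ shows that each $\sigma_k$ is uniform on its parity class. Hence all cylinders of length $k$ have equal mass. ∎

### Parameters

Fix a large absolute constant $L$, and put $\varepsilon_k=L^{-2^{k-1}}$. Implied constants in §§2–3 are absolute.

Set $t_0=0$ and $\ell_0=L$. For $k\ge1$ we choose a real number $T_k$ and numbers $T_k(\sigma)\in\tau_\sigma\mathbb Z$. Define
$$t_k=\frac1{T_k-t_{k-1}},\qquad \ell_k=\frac{\ell_{k-1}}{t_k^2},\qquad c_k=t_k\ell_{k-1},\qquad \eta_k=\frac{t_k}{\ell_{k-1}}.$$
We require
$$0<c_k\le1,\qquad \ell_{k-1}|T_k-T_k(\sigma)|\le\varepsilon_k\quad(\sigma\in\Sigma).\tag{1}$$
It follows that
$$\ell_k=\ell_{k-1}^3/c_k^2\ge L^{3^k},\qquad t_k\le1/\ell_{k-1}\le\varepsilon_k,\qquad t_{k-1}^2\le\varepsilon_k,\qquad t_{k+1}\le t_k^2.\tag{2}$$

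We use two ways of satisfying (1).

**Choice I.** By Dirichlet's simultaneous approximation theorem, arbitrarily large $T_k$ satisfy the second condition. So we can always arrange $c_k\le2^{-k^2}$.

**Choice II.** Suppose the $\tau_\sigma$ have a common multiple $\tau$, and let targets $\bar c_k\in(0,1]$ be given. Take $T_k=T_k(\sigma)$ to be the least multiple of $\tau$ with $T_k-t_{k-1}\ge\ell_{k-1}/\bar c_k$. Then
$$(1-\tau\varepsilon_k)\bar c_k\le c_k\le\bar c_k.\tag{3}$$

### Renormalization

Let $A_k(s)=it_k+s/\ell_k$. Given a path, define
$$F_k=J_{b_k}v_{-T_k(\sigma_{k-1})},\qquad h_k=\sigma_0F_1^{-1}\cdots F_k^{-1},\qquad f_k=A_k^{-1}F_kA_{k-1}.$$
We have $\sigma_{k-1}F_k^{-1}\in\Gamma\sigma_k$. Writing $\Lambda_{k,\sigma}=A_k^{-1}\sigma^{-1}\Lambda$, we get
$$h_k\in\Gamma\sigma_k,\qquad f_k(\Lambda_{k-1,\sigma_{k-1}})=\Lambda_{k,\sigma_k}.\tag{4}$$

Put $\delta_k=\ell_{k-1}(T_k-T_k(\sigma_{k-1}))$, so that $|\delta_k|\le\varepsilon_k$. Then
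$$f_k(s)=b_k\ell_k+\frac{w}{1+i\eta_kw},\qquad\text{where } w=s-b_k\ell_{k-1}+i\delta_k.\tag{5}$$
This follows from the identity
$$A_{k-1}(s)-b_k-iT_k(\sigma_{k-1})=\frac{1+i\eta_kw}{it_k}.$$

Finally, define
$$\zeta_0=0,\qquad \zeta_k=f_k(\zeta_{k-1}),\qquad m_k=\tfrac12\sum_{j\le k}c_j,\qquad y_k=-\operatorname{Im}\zeta_k-m_k.$$

**Lemma 2.**

(a) *If $|s|,|s'|\le6\ell_{k-1}$, then $f_k(s)-f_k(s')=(s-s')(1+O(t_k))$.*

(b) *We have $|\zeta_k-b_k\ell_k|\le2t_k^2\ell_k$. In particular, $|\zeta_k|\le2\ell_k$.*

(c) *We have*
$$y_k=\sum_{j\le k}\bigl(c_j(\omega_j-\tfrac12)+e_j\bigr),$$
*where $e_j=O(\varepsilon_j)$ depends only on $\sigma_0,\dots,\sigma_j$. In particular, $|\operatorname{Im}\zeta_k|\le2k$.*

*Proof.* By (5), the difference in (a) equals $(s-s')/((1+i\eta_kw)(1+i\eta_kw'))$. Both $\eta_kw$ and $\eta_kw'$ are $O(t_k)$, which proves (a).

Statement (b) is trivial for $k=0$. Assume it for $k-1$. By (2),
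$$w_k:=\zeta_{k-1}-b_k\ell_{k-1}+i\delta_k=\ell_{k-1}\bigl(b_{k-1}-b_k+O(\varepsilon_k)\bigr).$$
Put $D_k=1+i\eta_kw_k=1+O(t_k)$. Then
$$|\zeta_k-b_k\ell_k|=|w_k/D_k|\le2\ell_{k-1}=2t_k^2\ell_k,$$
which proves (b). Since $\eta_k\ell_{k-1}^2=c_k$, we also have
$$w_k/D_k=w_k-i\eta_kw_k^2/D_k=w_k-ic_k\omega_k+O(\varepsilon_k).$$
Taking imaginary parts proves (c). ∎

### Limit frames

Let $g_k(\alpha)=h_kA_kn_{\zeta_k}\in G$.

**Lemma 3.** *The maps $g_k$ converge uniformly to a continuous map $g:\mathcal P\to G$ with the following properties.*

(a) *For $k\ge0$, the matrix $g_k^{-1}g$ is lower triangular. Its diagonal entries are $1+O(t_{k+1})$, and its lower-left entry is $O(\eta_{k+1})$.*

(b) *If $\alpha,\alpha'$ split at $k$, then*
$$g(\alpha)^{-1}g(\alpha')=\begin{pmatrix}1\pm it_k&0\\0&1\mp it_k\end{pmatrix}+O(t_k^2).$$

(c) *The point $\xi(\alpha)=g(\alpha)(\infty)$ lies in $\Lambda$. The map $\xi$ is injective on the set of paths with any given $\sigma_0$.*

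*Proof.* Formula (5) gives
$$f_kn_{\zeta_{k-1}}=n_{\zeta_k}p_k,\qquad p_k=\begin{pmatrix}D_k^{-1}&0\\ i\eta_k&D_k\end{pmatrix}.$$
Thus $g_k=g_{k-1}p_k^{-1}$. Convergence and (a) follow from (2).

Suppose the paths split at $k$. They share $\zeta_{k-1}$ and $\delta_k$, so $D_k'-D_k=\pm it_k$. Also
$$g_k(\alpha)^{-1}g_k(\alpha')=p_k(p_k')^{-1}=\begin{pmatrix}D_k'/D_k&0\\ i\eta_k(D_k'-D_k)&D_k/D_k'\end{pmatrix}.$$
Together with (a) and $t_{k+1}\le t_k^2$, this proves (b).

By (4), $g_k(\infty)\in\Gamma\sigma_k(\infty)\subset\Lambda$, so $\xi(\alpha)\in\Lambda$. Explicitly,
$$\sigma_0^{-1}\xi(\alpha)=q_1+\cfrac1{q_2+\cfrac1{q_3+\cdots}},\qquad q_k=b_k-b_{k-1}+iT_k(\sigma_{k-1}).$$
Since $|q_k|\ge L-1$, the reciprocal of each tail has modulus less than $\frac14$. Rounding the real part therefore recovers $b_1$, hence $q_1$ and $\sigma_1$. Subtract $q_1$, invert, and repeat. ∎

**Lemma 4.** *Let $Q$ be a proper closed connected subgroup of $G$ containing $U$. Each $Q$-orbit in $X$ meets $\Gamma g(\alpha)N$ for only countably many $\alpha$.*

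*Proof.* By the classification of subalgebras of $\mathfrak{sl}_2(\mathbb C)$, either $Q$ fixes $\infty$, or $Q=v_tHv_{-t}$ with $H=\mathrm{PSL}_2(\mathbb R)$. In the first case, the relevant points $\xi(\alpha)$ lie in one $\Gamma$-orbit, and Lemma 3(c) applies.

In the second case, since $\Gamma$ is countable, it suffices to fix a coset $g_*H\subset G$ and consider the set of paths with $g(\alpha)v_y\in g_*H$ for some real $y$. Fix such a pair $(\alpha,y)$. Let $(\alpha',y')$ be another, with $\alpha'$ splitting from $\alpha$ at $k$. Then
$$v_{-y}\,g(\alpha)^{-1}g(\alpha')\,v_{y'}\in H.$$
By Lemma 3(b), the upper-left entry is $1\pm it_k+O((1+|y|)t_k^2)$. This is not real for large $k$. So the set is discrete, hence countable. ∎

## 3. Locating all returns to the core

For $\sigma\in\Sigma$ with the parity of $k$, consider the $U$-orbit
$$\chi_{k,\sigma}(r)=\Gamma\sigma A_kn_{r-im_k},\qquad r\in\mathbb R.$$
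By (4), it contains one marked point for each path of length $k$ ending at $\sigma$:
$$x_k(\alpha):=\Gamma g_k(\alpha)v_{y_k(\alpha)}=\chi_{k,\sigma_k}(\operatorname{Re}\zeta_k(\alpha)).\tag{6}$$

The next lemma shows that these points account for every visit near the convex core. For $R>1$, let $W_R\subset X$ be the set of frames based at distance less than $\log R$ from the core. These open sets exhaust $X$. Put $\ell_{-1}=0$.

**Lemma 5.** *Suppose $R+k/2\le\ell_{k-1}$ and $\chi_{k,\sigma}(r)\in W_R$. Then there are a path with $\sigma_k=\sigma$ and an index $0\le j<k$ such that*
$$|r-\operatorname{Re}\zeta_k|\le9\ell_j+R,\qquad |y_k|\ge\tfrac12\ell_{j-1}-R.$$

*Proof.* There is $s_k\in\Lambda_{k,\sigma}$ with $|s_k-(r-im_k)|<R$. Otherwise the hemisphere of radius $R$ would separate $(r-im_k,1)$ from the convex hull of $\Lambda_{k,\sigma}$, and their distance would be at least $\log R$. In particular, $|\operatorname{Im}s_k|\le\ell_{k-1}$.

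We build the path backwards from $\sigma_k=\sigma$. Suppose that $n\ge1$, that $s_n\in\Lambda_{n,\sigma_n}$, and that $|\operatorname{Im}s_n|\le\ell_{n-1}$. The point $z=A_n(s_n)$ lies in $K$ and satisfies $|\operatorname{Im}z|\le t_n+t_n^2$. By the definition of $K$,
$$\operatorname{dist}(\operatorname{Re}z,\{0,1\})\le2(\operatorname{Im}z)^2\le3t_n^2.$$
So $|s_n-b_n\ell_n|\le4\ell_{n-1}$ for some $b_n\in\{0,1\}$. Set $\sigma_{n-1}=\sigma_nJ_{b_n}$ and $s_{n-1}=f_n^{-1}(s_n)$. By (4) and (5),
$$s_{n-1}\in\Lambda_{n-1,\sigma_{n-1}},\qquad |s_{n-1}|\le6\ell_{n-1}.$$

Stop on reaching an index $j$ with $j=0$ or $|\operatorname{Im}s_j|>\ell_{j-1}$. Complete the path arbitrarily. By Lemma 2(a),(b) and $\ell_jt_{j+1}\le1$,
$$s_k-\zeta_k=(s_j-\zeta_j)\prod_{n=j+1}^k(1+O(t_n))=s_j-\zeta_j+O(1).$$
Hence $|s_k-\zeta_k|\le9\ell_j$. If $j\ge1$, then also
$$|\operatorname{Im}(s_k-\zeta_k)|\ge\ell_{j-1}-2j-O(1)\ge\tfrac12\ell_{j-1}.$$
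Both conclusions follow, because $s_k-\zeta_k$ is within $R$ of $r-\operatorname{Re}\zeta_k+iy_k$. ∎

## 4. The invariant measure

From now on, assume $\sum c_k^2<\infty$. By Lemma 2(c), $y_k$ converges to a function $y$ on a set $\mathcal P_0$ of full $\nu$-measure. On this set, define
$$x(\alpha)=\lim_kx_k(\alpha)=\Gamma g(\alpha)v_{y(\alpha)}.$$

Suppose $\alpha$ and $\alpha'$ agree from index $m$ on, and put $\Delta_k=\zeta_k(\alpha')-\zeta_k(\alpha)$. For $k>m$ the two paths have the same map $f_k$. Lemma 2 gives $\Delta_k=\Delta_{k-1}(1+O(t_k))$, so $\Delta_k$ converges, uniformly for fixed $m$. Therefore $\mathcal P_0$ is a union of tail classes, and (6) gives
$$x(\alpha')=x(\alpha)u_{\rho(\alpha,\alpha')},\qquad \rho(\alpha,\alpha')=\lim_k\operatorname{Re}\Delta_k.\tag{7}$$

Define a successor map $S$ by binary addition. If $m\ge1$ is the first index with $b_m=0$, replace the initial bits $1,\dots,1,0$ by $0,\dots,0,1$. Keep $\sigma_m,\sigma_{m+1},\dots$ fixed, and recompute the earlier vertices.

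Outside the countable set of paths with eventually constant bits, $S$ is a bijection whose orbits are the tail classes. It is piecewise a prefix exchange, so it preserves $\nu$. It is ergodic by Lemma 1.

For $\alpha'=S\alpha$, Lemma 2(b) gives $\Delta_m=\ell_m+O(\ell_{m-1})$. Consequently
$$\tfrac12\ell_m\le\operatorname{Re}\Delta_k\le2\ell_m\qquad(k\ge m).\tag{8}$$
Write $\rho(\alpha)=\rho(\alpha,S\alpha)$, and define a Borel measure on $X$ by
$$\mu(W)=\int_{\mathcal P_0}\int_0^{\rho(\alpha)}\mathbf 1_W(x(\alpha)u_s)\,ds\,d\nu(\alpha).$$

**Proposition 6.** *Suppose that $\sum c_k<\infty$, or that $\inf_k kc_k>0$. Then $\mu$ is an infinite, conservative, ergodic, $U$-invariant Radon measure.*

*Proof.* By (7), $\mu$ is an equivariant image of the natural measure for the suspension flow over $(\mathcal P_0,\nu,S)$ with roof $\rho$. So it is invariant, conservative and ergodic. By (8), its mass is at least $\sum_m2^{-m-1}\ell_m=\infty$.

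It remains to prove $\mu(W_R)<\infty$. Let $\rho_k(\alpha)=\operatorname{Re}(\zeta_k(S\alpha)-\zeta_k(\alpha))$ if one of $b_1,\dots,b_k$ is zero, and let $\rho_k(\alpha)=0$ otherwise.

Binary addition linearly orders the paths of length $k$ with a given endpoint. By (8), $\operatorname{Re}\zeta_k$ increases in this order. So the corresponding intervals $[\operatorname{Re}\zeta_k,\operatorname{Re}\zeta_k+\rho_k)$ are disjoint. Since $W_R$ is open, Fatou's lemma and (6) give
$$\mu(W_R)\le\liminf_k\frac1{3\cdot2^k}\sum_\sigma\operatorname{Leb}\{r:\chi_{k,\sigma}(r)\in W_R\}.$$
By Lemma 5, it follows that
$$\mu(W_R)\le\sup_k\sum_{j\ge0}(18\ell_j+2R)\,\nu\{|y_k|\ge\tfrac12\ell_{j-1}-R\}.\tag{9}$$

If $\sum c_k<\infty$, the $y_k$ are uniformly bounded, so only boundedly many $j$ contribute.

In the other case, (2) gives $\ell_j\le Cj^2\ell_{j-1}^3$ for $j\ge1$. By Lemma 2(c),
$$\int e^{\pm y_k}\,d\nu\le C'\prod_j\cosh(c_j/2)<\infty,$$
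uniformly in $k$. Thus the probability in (9) is at most $C''e^{R-\ell_{j-1}/2}$, and the sum converges. ∎

## 5. Proof of Theorem A

For $d=1$, use Choice I. For $d=1+\beta$ with $0<\beta\le1$, use Choice II with
$$\bar c_k=2^{-k/\beta}/k.$$
In both cases $\sum c_k<\infty$. So $\mathcal P_0=\mathcal P$, and $x_k\to x$ uniformly. Put
$$Y=x(\mathcal P)U.$$

**Closedness and minimality.** Suppose $x(\alpha)u_s\in W_R$. Then $x_k(\alpha)u_s\in W_R$ for large $k$. Since the $y_k$ are uniformly bounded, the index $j$ in Lemma 5 is bounded in terms of $R$. Hence
$$x_k(\alpha)u_s=x_k(\alpha^{(k)})u_{s_k}$$
for some paths $\alpha^{(k)}$ and times $|s_k|\le C_R$. Passing to a subsequence, we obtain
$$Y\cap W_R\subset\{x(\alpha')u_{s'}:\alpha'\in\mathcal P,\ |s'|\le C_R\}.$$
The right side is a compact subset of $Y$. As the open sets $W_R$ exhaust $X$, the set $Y$ is closed.

By (7) and Lemma 1, the closure of any orbit in $Y$ contains $x(\mathcal P)$, so it equals $Y$. Since $\pi$ is proper, part 1 follows.

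**Dimension.** For a cylinder $C\subset\mathcal P$ and a compact interval $I$ of positive length, consider the piece
$$\Pi(C,I)=\{g(\alpha)n_{s+iy(\alpha)}:\alpha\in C,\ s\in I\}\subset G.$$
The lift of $Y$ is a countable union of $\Gamma$-translates of such pieces, where $C$ may be taken as small as we like for each $I$. Every nonempty relatively open subset of the lift contains a translate of a piece. The same holds for $\pi(Y)$, using the sets $\Pi(C,I)o$.

If $\alpha,\alpha'$ split at $k$, Lemmas 2 and 3 give
$$\operatorname{dist}(g(\alpha),g(\alpha'))=O(\varepsilon_k),\qquad |y(\alpha)-y(\alpha')|\le\sum_{j\ge k}c_j+O(\varepsilon_k).\tag{10}$$

Suppose $d=1$. By (10), each piece lies within $O_I(2^{-k^2})$ of $3\cdot2^k$ arcs of bounded length. So the piece and its projection have dimension $1$. By Lemma 3(c), they contain arcs of uncountably many distinct orbits or horocycles. Two distinct horocycles in $\mathbb H^3$ share at most two points. Thus neither set has $\sigma$-finite length, and neither $Y$ nor $\pi(Y)$ is a countable union of submanifolds.

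Suppose $d=1+\beta>1$. Paths splitting at $k$ have different values of $\omega_k$. Moreover,
$$\bar c_k-\sum_{j>k}\bar c_j\ge\frac{2^{-k/\beta}}{k(k+1)}.$$
The $\varepsilon_k$ decay doubly exponentially. So for large $k$, (3) and Lemma 2(c) give
$$\frac{2^{-k/\beta}}{4k^2}\le|y(\alpha)-y(\alpha')|\le\frac{3\cdot2^{-k/\beta}}k.\tag{11}$$
It follows that $I\times y(C)$ has Hausdorff dimension $1+\beta$. The upper bound comes from covering by cylinders. The lower bound is the mass distribution principle for $\operatorname{Leb}\times y_*(\nu|_C)$.

By (10) and (11), the distance between $g(\alpha)$ and $g(\alpha')$ is negligible compared with $|y(\alpha)-y(\alpha')|$ as $k\to\infty$. Therefore, for $C$ small enough in terms of $I$, both maps
$$(s,y(\alpha))\mapsto g(\alpha)n_{s+iy(\alpha)},\qquad (s,y(\alpha))\mapsto g(\alpha)n_{s+iy(\alpha)}o$$
are bi-Lipschitz on $I\times y(C)$. This proves the dimension statement.

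For $1<d<2$, the dimension rules out a countable union of submanifolds. For $d=2$, (11) covers $y(\mathcal P)$ by intervals of total length $O(1/k)$. Then $Y$ and $\pi(Y)$ have dimension $2$ but zero area, which again rules it out. This proves part 2.

**Unique invariant measure.** Existence is Proposition 6. For uniqueness, consider the surjection
$$\Phi:\mathcal P\times\mathbb R\to Y,\qquad \Phi(\alpha,s)=x(\alpha)u_s.$$
It is locally injective. Indeed, for fixed $\sigma_0$ its lift to $G$ is injective by Lemma 3(c), and $G\to X$ is a covering.

An invariant Radon measure $\mu'$ on $Y$ therefore pulls back to a Radon measure on $\mathcal P\times\mathbb R$: a Borel set on which $\Phi$ is injective receives the $\mu'$-mass of its image. This pullback determines $\mu'$. It is translation invariant, so it equals $\nu'\times\operatorname{Leb}$ for a finite measure $\nu'$.

For a prefix exchange $\alpha\mapsto\alpha'$, the map
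$$(\alpha,s)\mapsto(\alpha',s-\rho(\alpha,\alpha'))$$
preserves $\Phi$, by (7). Thus $\nu'$ is invariant under prefix exchanges. By Lemma 1, it is a multiple of $\nu$. This proves part 3.

**Position in the core.** Take the path with $\sigma_0=1$ and all $b_k=0$. All the maps $F_k$ and $A_k$ preserve the extended imaginary axis, and each $\zeta_k$ is imaginary. So $g(\alpha)v_{y(\alpha)}$ preserves this axis, and the corresponding horocycle crosses the plane above it orthogonally. Under the hypothesis of part 4, that plane is a face of the convex hull of $\Lambda$. The horocycle therefore enters the interior of the hull. ∎

## 6. Proof of Theorem B

Use Choice II with $\bar c_k=k^{-\theta}$. Then
$$\sum c_k^2<\infty,\qquad \sum c_k=\infty,\qquad \inf_k kc_k>0.$$
Let $\mu_\theta$ be the measure of Proposition 6. It is carried by $x(\mathcal P_0)U\subset\mathcal E$.

**Support.** Fix $\alpha\in\mathcal P$, $y_*\in\mathbb R$ and $\epsilon>0$. Keep the first $k$ steps of $\alpha$, with $k$ large. Since $c_j\to0$ and $\sum c_j=\infty$, we can choose further bits $\omega_{k+1},\dots,\omega_n$ so that $|y_n-y_*|<\epsilon$.

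By Lemma 2(c) and Chebyshev's inequality, $|y-y_n|<\epsilon$ on at least half of the resulting cylinder, if $k$ is large enough. On that cylinder, $g$ is within $O(\varepsilon_{k+1})$ of $g(\alpha)$. Since $\rho\ge1$, every neighbourhood of $\Gamma g(\alpha)v_{y_*}$ has positive $\mu_\theta$-measure. By $U$-invariance,
$$\Gamma g(\alpha)N\subset\operatorname{supp}\mu_\theta\qquad\text{for every }\alpha.$$

By geometric finiteness, all but countably many limit points are conical. By Lemma 3(c), some $\xi(\alpha)$ is conical. The group $\Gamma$ is Zariski dense, because $\Lambda$ contains both $i\tau\mathbb Z$ and $1+i\tau\mathbb Z$ and so lies in no circle.

For a Zariski dense Kleinian group, $\Gamma gN$ is dense in $\mathcal E$ whenever $g(\infty)$ is conical [MS, §3.1]. This proves part 1.

**Singularity.** By Lemma 4, an orbit of a proper closed connected subgroup containing $U$ involves only countably many paths. Since $\nu$ has no atoms, the orbit has zero $\mu_\theta$-mass.

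In particular, $x(\mathcal P_0)U$ meets each $N$-orbit in countably many $U$-orbits. By Fubini's theorem, this set is null for every $N$-invariant Radon measure. This proves part 2.

**Inequivalence.** Consider the geodesic ray $\gamma(t)=g(\alpha)(0,e^t)$, $t\ge0$, which ends at $\xi(\alpha)$. We claim that a set of times has relatively compact image in $M$ if and only if it lies within bounded distance of $\{\log\ell_k\}$.

By Lemma 3(a) and $\eta_{k+1}\ell_k=t_{k+1}$, the point $\gamma(\log\ell_k)$ is within $O(1)$ of
$$g_k(0,\ell_k)=h_k(A_k(\zeta_k),1).$$
Since $|A_k(\zeta_k)|\le3$, it is within $O(1)$ of $h_ko$. In turn, $h_{k+1}o$ is within $O(1)$ of $h_k(iT_{k+1}(\sigma_k),1)$.

So between times $\log\ell_k$ and $\log\ell_{k+1}$, the ray stays within $O(1)$ of the $h_k$-image of the geodesic from $(0,1)$ to $(iT_{k+1}(\sigma_k),1)$. Along this geodesic, the logarithm of the height equals the distance to the nearer endpoint, up to $O(1)$. Since $h_k\in\Gamma\sigma_k$ and $\sigma_k(\infty)$ is parabolic, the claim follows.

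Now suppose $\mu_\theta$ is not singular to a translate of $\mu_{\theta'}$ by the normalizer of $U$. This normalizer fixes $\infty$. Hence some endpoint $\xi$ for $\theta$ is $\Gamma$-equivalent to some endpoint for $\theta'$.

The two rays then stay a bounded distance apart in $M$. By the claim, $\{\log\ell_k\}$ and $\{\log\ell_k'\}$ are at finite Hausdorff distance. Their gaps tend to infinity, so
$$\log\ell'_{k+m}=\log\ell_k+O(1)$$
for some fixed integer $m$. But (2) and (3) give
$$\log\ell_k-3\log\ell_{k-1}=2\theta\log k+o(1),$$
and likewise for $\theta'$. Therefore $\theta=\theta'$. ∎

## 7. Proof of Theorem C

Here the spikes of the bending lamination take the place of the tangency points. The Baire argument is modelled on the proof of topological transitivity in [MS].

Let $\lambda$ be a minimal component of the bending lamination that is not a closed geodesic. We use two standard facts; see [EM].

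- The bending measure has no atom on $\lambda$. So the convex hull has a unique support plane along each lifted leaf of $\lambda$, and this plane varies continuously.
- Some complementary region of $\lambda$ has a spike. Far into the spike there are no other bending lines. So two distinct asymptotic lifted leaves of $\lambda$ lie in the same support plane.

Let $a_t(z)=e^tz$, and define
$$Z=\bigl\{\Gamma g\in\mathcal E:\ g^{-1}\Lambda\subset\{\operatorname{Im}z\ge0\}\cup\{\infty\}\bigr\}.$$
This set is closed and invariant under $U$ and $a_t$. Its frames are based on support planes, so $\pi(Z)$ misses the interior of the core. That interior is nonempty, since $\Lambda$ lies in no circle.

Let $B\subset Z$ consist of the frames $\Gamma g$ for which the geodesic from $g(0)$ to $g(\infty)$ is a lifted leaf of $\lambda$. By the first fact, $B$ is homeomorphic to the compact set of unit tangent vectors to $\lambda$. Any $a_t$-minimal subset projects onto $\lambda$, so it and its reversal cover $B$. Thus every point of $B$ lies in a compact $a_t$-minimal set.

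By the second fact, there are $x_0\in B$ and $r\ne0$ with $x_0u_r\in B$. Let $B_0$ be the minimal set containing $x_0$. For all $t$,
$$x_0a_{-t}u_{re^t}=x_0u_ra_{-t}\in B.$$
Every backward half-orbit of $x_0$ is dense in $B_0$. Hence each of the open sets
$$\{x\in B_0:\ \operatorname{dist}(xu_s,B)<1\text{ for some }|s|>n\}$$
is dense in $B_0$. Choose $x=\Gamma g$ in their intersection, and let $\chi=\pi(xU)$. We exclude each alternative in (R).

**The horocycle is not closed.** The map $s\mapsto xu_s$ is injective, since $\Gamma$ has no parabolics. It is not proper, by the choice of $x$. So $xU$ is not closed. Take $x'\in\overline{xU}\setminus xU$; then $x'\in Z$.

If $\chi$ were closed, it would contain $\pi(x'U)$. By countability, suitable lifts of the two horocycles would share three points, and so would coincide. The stabilizer of $\mathbb R\times\{1\}$ in $G$ consists of the maps $z\mapsto\pm z+s$ with $s$ real. The plus sign gives $x'\in xU$. The minus sign, together with $x,x'\in Z$, forces $\Lambda$ into a circle. Both are impossible.

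**The closure is neither $M$ nor a compact horosphere.** It lies in $\pi(Z)\ne M$, and $M$ has no cusps.

**The closure is not a properly immersed surface parallel to a totally geodesic one.** Suppose it were. By countability and analyticity, some lift of the surface contains $g(\mathbb R\times\{1\})$. After applying $g^{-1}$, this lift is a Euclidean half-plane containing $\mathbb R\times\{1\}$.

If the half-plane is not vertical, it is transverse at $o$ to the unique support plane there. It then meets the interior of the convex hull, contradicting $\overline\chi\subset\pi(Z)$. So the lift is the support plane $P$ determined by $g$. By proper immersion, its $\Gamma$-translates are locally finite.

Since $x$ is $a_t$-recurrent, there are distinct $\gamma_n\in\Gamma$ and times $s_n\to\infty$ with $\gamma_nga_{s_n}\to g$. Then $\gamma_nP\to P$, so $\gamma_nP=P$ for large $n$.

Let $l$ be the leaf through $go$. It has trivial stabilizer, so the $\gamma_nl$ are distinct bending lines in $P$ converging to $l$. But bending lines in $P$ are sides of the convex hull of $\partial P\cap\Lambda$, and these sides form a locally finite family. This is a contradiction. ∎
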